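\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ev}{ev}

\title[Fillings of links of del Pezzo cones]{Symplectic fillings of links of cones over del Pezzo surfaces and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to diffeomorphism, the symplectically aspherical fillings of the link of the cone over a del Pezzo surface of degree $5$, $6$ or $7$, and its Stein fillings in degrees $2$, $3$ and $4$. In degree $6$ there are exactly two. We apply this to factorizations of fibered Dehn twists and to closed monotone symplectic $6$-manifolds.
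\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the classification of symplectic fillings in dimension six. By a \emph{symplectic filling} of a contact manifold $(Y,\xi)$ we mean a strong one: a compact connected symplectic manifold $(W,\omega)$ with $\partial W=Y$ such that, near the boundary, $\omega$ has a primitive that restricts to a positive contact form for $\xi$. It is \emph{symplectically aspherical} if $\omega$ integrates to zero over every sphere. Exact fillings and Stein fillings are of this kind.

Many contact $3$-manifolds have a finite list of such fillings with more than one entry. McDuff \cite{McD90} found that the standard lens space $L(4,1)$ has exactly two. Lisca \cite{Lis} treated all lens spaces, and Ohta--Ono \cite{OO03} the links of cones over elliptic curves. These results show that the fillings of certain singularity links are accounted for by algebraic geometry.

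In higher dimensions the known classifications are uniqueness theorems. The first is due to Eliashberg--Floer--McDuff \cite{McD91} for the standard sphere. It was extended by Barth--Geiges--Zehmisch \cite{BGZ} to simply connected subcritically fillable manifolds. Bowden--Gironella--Moreno \cite{BGM} and Geiges--Kwon--Zehmisch \cite{GKZ} treated $ST^*T^n$, and Kwon--Oba \cite{KO} treated $ST^*S^{2k+1}$ (see \cite{KO} for independent work of Bimmermann--Stratmann--Zehmisch). Recently Zhou \cite{Zho} determined the homology of Liouville fillings for the boundaries of many hypersurface complements in $\CP^n$, and the diffeomorphism type for $ST^*\mathbb{RP}^n$ with $n\geq3$ odd. At the other extreme, Oba \cite{Oba18} gave examples with infinitely many Stein fillings. This leaves the problem of finding a higher-dimensional counterpart of McDuff's theorem on $L(4,1)$. We know of no earlier contact manifold of dimension greater than three whose fillings were shown to be finite in number without being unique.

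Let $D$ be a del Pezzo surface of degree $d$, where $2\le d\le7$, with a K\"ahler form $\omega_D$ in the class $c_1(D)$. By Moser's argument $(D,\omega_D)$ depends only on $d$ up to symplectomorphism. Its Boothby--Wang bundle $(Y_d,\xi_d)$ is the link of the anticanonical cone over $D$. Fillings come from the \emph{del Pezzo threefolds} $X$, which contain such a surface as a smooth member of $|-\frac12K_X|$ (see \cite{IP}):
\begin{itemize}
\item for $d=2,3,4,5$: the quartic double solid, the cubic, the intersection of two quadrics, and a linear section of $\mathrm{Gr}(2,5)$, respectively;
\item for $d=6$: the flag manifold of $\mathbb C^3$, and $\CP^1\times\CP^1\times\CP^1$;
\item for $d=7$: the blow-up of $\CP^3$ at a point.
\end{itemize}
The complement $W_X$ of an open tubular neighborhood of the surface is a Stein filling of $(Y_d,\xi_d)$, and it is the Milnor fiber of a smoothing of the cone. The two smoothings for $d=6$ are well known \cite{Alt}; their Milnor fibers have second Betti numbers $1$ and $2$.

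\begin{theorem}\label{thm:main}
Let $(W,\omega)$ be a symplectically aspherical filling of $(Y_d,\xi_d)$.
\begin{enumerate}
\item If $5\le d\le7$, then $W$ is diffeomorphic to $W_X$ for a del Pezzo threefold $X$ of degree $d$. Hence, up to diffeomorphism, $(Y_6,\xi_6)$ has exactly two symplectically aspherical fillings, while $(Y_5,\xi_5)$ and $(Y_7,\xi_7)$ have exactly one.
\item If $2\le d\le4$, then $W$ is simply connected and has the Betti numbers of $W_X$. It is diffeomorphic to $W_X$ if and only if the finite group $H^4(W;\Z)$ vanishes. In particular, every Stein filling is diffeomorphic to $W_X$.
\end{enumerate}
\end{theorem}

We do not know whether the finite group in (2) can be non-zero, and we do not treat the degrees $1$, $8$ and $9$.

The proof occupies Sections \ref{sec:moduli} and \ref{sec:topology}. Its starting point is the idea of Kwon--Oba \cite{KO}, a form of the degree method of \cite{McD91,BGZ}. One closes up the filling with a divisor and considers spheres that meet the divisor once. They cannot bubble, and the intersection point gives a section of their universal family, which carries the topology of the divisor into the filling. Mapping degrees of such families were also used by Pieloch \cite{Pie} to study $\pi_1$ and $H_2$.

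Two things are different here. First, the degree of the evaluation map depends on the unknown filling. We compute it from the $(-1)$-curves of $D$, by placing the constraints inside $D$. The resulting identity resembles Beauville's computation \cite{Bea} with primitive classes of complete intersections. Second, a neighborhood of $D$ no longer determines $b_3$ or the Pontryagin class. We obtain both by showing that the count of tori of degree one vanishes and then applying Getzler's relation \cite{Get}.

Section \ref{sec:app} contains two applications. We determine the possible lengths of positive factorizations of the fibered Dehn twist on the complement of an anticanonical curve in $D$ (Theorem \ref{thm:twist}). We also consider the open question whether every closed monotone symplectic $6$-manifold is diffeomorphic to a Fano threefold; see Fine--Panov \cite{FP}, and \cite{LP,CK} for results that assume a Hamiltonian torus action. Theorem \ref{thm:fano} gives a positive answer, with no group action, when half the first Chern class is dual to a connected symplectic hypersurface and has cube $5$, $6$ or $7$. Symplectic $6$-manifolds containing other rational surfaces as hyperplane sections were studied in \cite{KO20,KO}.

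\section{Moduli spaces of holomorphic curves}\label{sec:moduli}

\subsection{Capping off a filling}\label{sec:cap}

Write $\Lambda=H_2(D;\Z)=H^2(D;\Z)$ and $h=c_1(D)$. The lattice $\Lambda$ has signature $(1,9-d)$, and $h^2=d$. We use the following classical facts \cite[Chapter 8]{Dol}.

The irreducible curves $C$ with $h\cdot C=1$ are the $(-1)$-curves. The set $\E$ of their classes generates $\Lambda$, and has $56,27,16,10,6,3$ elements for $d=2,\dots,7$. Distinct elements have intersection number $0$ or $1$, except that $e\cdot(h-e)=2$ when $d=2$. For $d\le6$ their sum is a multiple of $h$. For $d=6$ the curves form a hexagon. For $d=7$ they form a chain $e_1,e_0,e_2$, and $h=3e_0+2e_1+2e_2$.

A \emph{conic class} is a class $f$ with $f^2=0$ and $h\cdot f=2$. It is the fiber class of a ruling with $8-d$ singular fibers. The singular fibers of these rulings are exactly the pairs of $(-1)$-curves with intersection number $1$. An irreducible curve with $h\cdot C=2$ is a smooth fiber of such a ruling, or else $d=2$ and its class is $h$.

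A \emph{del Pezzo pair} is a closed connected symplectic $6$-manifold $(M,\Omega)$ with a symplectic embedding $i\colon(D,\omega_D)\to(M,\Omega)$ such that the Poincar\'e dual $H$ of $[D]$ satisfies
\[
i^*H=h,\qquad [\Omega]=H\ \text{ on }\pi_2(M).
\]
The del Pezzo threefolds are examples. We denote by $N(D)$ a closed tubular neighborhood of $D$.

\begin{lemma}\label{lem:cap}
Every symplectically aspherical filling $W$ of $(Y_d,\xi_d)$ is diffeomorphic to $M\setminus\operatorname{Int}N(D)$ for a del Pezzo pair $(M,D)$.
\end{lemma}

\begin{proof}
After attaching part of the symplectization and rescaling, the boundary carries the Boothby--Wang contact form. The symplectic cut along it gives $M$ and $D$, with $i^*H=h$. Since $h$ is primitive, $Y_d$ is simply connected. A sphere in $M$ can be made to meet $N(D)$ in fiber disks, and their boundaries bound disks in $Y_d$. Its class is therefore the sum of a spherical class of $W$ and a class of $N(D)$. Both $[\Omega]$ and $H$ vanish on the first, and they agree on the second.
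\end{proof}

From now on we fix a del Pezzo pair and put $W=M\setminus\operatorname{Int}N(D)$. We identify $H_2(M;\Z)$ with $H^4(M;\Z)$, so that $i_*i^*\alpha=H\alpha$. Set
\[
R=i^*H^2(M;\Q),\qquad V=\ker\big(i_*\colon\Lambda_\Q\to H^4(M;\Q)\big).
\]
By Poincar\'e duality $V=R^\perp$. Since $h\in R$ and $h^2>0$, the space $V$ is negative definite and $\Lambda_\Q=R\oplus V$. For $\beta\in H_2(M;\Z)$ let
\[
\E_\beta=\{e\in\E\mid i_*e=\beta\}.
\]

\subsection{The moduli space of lines}

Let $J$ be an $\Omega$-tame almost complex structure that restricts to the complex structure of $D$. The \emph{degree} of a curve is its intersection number with $D$. A curve not contained in $D$ meets it positively, with local index one exactly at the transverse intersections \cite[Proposition 7.1]{CM}. A \emph{line} is a $J$-holomorphic sphere of degree one. Thus a line is either a $(-1)$-curve of $D$, or meets $D$ transversely at a single point.

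By the usual transversality arguments (\cite[Chapters 3 and 6]{MS}, \cite[Section 1.2]{Zin11}), a generic perturbation of $J$ away from $D$ has two further properties.
\begin{itemize}
\item[(G1)] Simple spheres and tori not contained in $D$ are regular.
\item[(G2)] Among lines not contained in $D$, the non-embedded ones, and the pairs of distinct ones that meet outside $D$, occur in real codimension at least two.
\end{itemize}

Let $u$ be a sphere of degree $k\ge1$ in $D$. Its linearized operator preserves $u^*TD$. It induces a real linear Cauchy--Riemann operator on the pullback of the normal bundle of $D$, a line bundle of degree $k$. By the similarity principle \cite[Appendix C]{MS}, this operator has the following property.
\begin{itemize}
\item[(N)] It is surjective, and the evaluation of its kernel at any $k+1$ distinct points is an orientation-preserving isomorphism.
\end{itemize}
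The orientation is preserved because the evaluation remains an isomorphism along the straight path to a complex linear operator.

Let $\beta$ be a class with $H(\beta)=1$ and $c_1(M)(\beta)=2$. By adjunction, every class $i_*e$ with $e\in\E$ is of this kind. Let $\M_\beta$ be the space of unparametrized lines in the class $\beta$. Let $\pi\colon\U_\beta\to\M_\beta$ be the universal family and $\ev\colon\U_\beta\to M$ the evaluation map.

\begin{lemma}
The space $\M_\beta$ is a closed oriented $4$-manifold, and $\pi$ is an oriented $2$-sphere bundle.
\end{lemma}

\begin{proof}
Every non-constant sphere has positive integral area, and a line has area one. So lines are simple and no bubbling occurs. Lines not contained in $D$ are regular by (G1). For a line in $D$ we have $u^*TD=\O(2)\oplus\O(-1)$, so it is regular by (N). The dimension is $2c_1(M)(\beta)=4$.
\end{proof}

Let $\M_\beta^\circ$ be the complement of the finitely many lines in $D$. The intersection point with $D$ defines a section $\sigma\colon\M^\circ_\beta\to\U_\beta$, and we write $\phi=\ev\circ\sigma\colon\M_\beta^\circ\to D$. Put
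\[
n_\beta=\deg(\ev),\qquad
\langle y,y'\rangle_\beta=\int_{\M_\beta}\pi_*\ev^*y\smile\pi_*\ev^*y'\quad(y,y'\in H^4(M;\Q)).
\]
These are the genus zero Gromov--Witten invariants with one point constraint and with two curve constraints.

The class $\ev^*H$ restricts to a generator on each fiber. By the Leray--Hirsch theorem, with coefficients in any field, $\ev^*\alpha$ is pulled back from $\M_\beta$ whenever $\alpha$ has degree two and $\alpha(\beta)=0$. Consequently, if $\alpha,\alpha',\alpha''\in H^2(M;\Q)$ vanish on $\beta$, then
\begin{equation}\label{eq:pullback}
\langle\alpha\alpha',y\rangle_\beta=0\ \text{ for all }y,\qquad n_\beta\int_M\alpha\alpha'\alpha''=0.
\end{equation}

\subsection{Constraints inside the divisor}

Define a self-adjoint endomorphism of $\Lambda_\Q$ by
\[
S_\beta\gamma=n_\beta\gamma+\sum_{e\in\E_\beta}(e\cdot\gamma)\,e .
\]

\begin{proposition}\label{prop:lines}
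For all $\gamma,\gamma'\in\Lambda_\Q$ we have $\langle i_*\gamma,i_*\gamma'\rangle_\beta=S_\beta\gamma\cdot\gamma'$. In particular, $S_\beta$ vanishes on $V$ and takes values in $R$.
\end{proposition}

\begin{proof}
We may assume that the classes are integral. Represent them by closed oriented surfaces $\Gamma,\Gamma'\subset D$ transverse to each other and to the $(-1)$-curves. Arrange that each point of $\Gamma\cap\Gamma'$ is a regular value of $\phi$ lying on no $(-1)$-curve. The left-hand side is the intersection number of
\[
\ev\times\ev\colon\U_\beta\times_{\M_\beta}\U_\beta\to M\times M
\]
with $\Gamma\times\Gamma'$.

A line not contained in $D$ that meets both surfaces passes through a point $z\in\Gamma\cap\Gamma'$. Such a line is positively transverse to $D$. Near it, the intersection problem therefore reduces to that of $\phi^{-1}(\Gamma)$ and $\phi^{-1}(\Gamma')$ in $\M_\beta$. For the same reason, the local degree of $\phi$ at this line equals the local degree of $\ev$. So the lines through $z$ contribute $n_\beta$ times the sign of $z$, and the total is $n_\beta\,\gamma\cdot\gamma'$.

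A line in $D$ of class $e$ meets $\Gamma$ and $\Gamma'$ at distinct points. By (N), the two conditions normal to $D$ are cut out transversely and positively. The remaining conditions are the intersections with $\Gamma$ and $\Gamma'$ inside $D$. The line thus contributes $(e\cdot\gamma)(e\cdot\gamma')$.
\end{proof}

The same argument applies to two other kinds of curves. We write $\langle\cdots\rangle_{g,B}$ for the Gromov--Witten invariants of genus $g$ in the class $B$. For $A\in H_2(M;\Z)$ of degree two, put $m_A=\langle\pt,\pt\rangle_{0,A}$. The hypothesis of the next lemma will be verified in Proposition \ref{prop:degree}.

\begin{lemma}\label{lem:more}
Assume that $[\Omega]=H$ and $c_1(M)=2H$.
\begin{enumerate}
\item If $H(A)=2$ and $\gamma,\gamma'\in V$, then
\[
m_A\,\gamma\cdot\gamma'+\sum_{f}(f\cdot\gamma)(f\cdot\gamma')=0,
\]
where $f$ runs over the conic classes with $i_*f=A$.
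\item If $H(\beta)=1$ and $\gamma,\gamma'\in\Lambda_\Q$, then $\langle i_*\gamma,i_*\gamma'\rangle_{1,\beta}=\langle\pt\rangle_{1,\beta}\,\gamma\cdot\gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take generic representatives $\Gamma,\Gamma'\subset D$ as before. We count curves with marked points in fiber products of the universal family, so that marked points may coincide. This makes no difference once the constraints are perturbed to generic position in $M$.

(1) We compute $\langle\pt,i_*\gamma,i_*\gamma'\rangle_{0,A}$, which is zero, using a generic point $z_0\in D$.

No reducible or multiply covered curve satisfies the constraints. Indeed, it would contain a line through $z_0$, and this line meets $D$ nowhere else. A second line would then have to meet the first and both surfaces. It cannot lie in $D$, since it would pass through $z_0$. So it passes through a point $z\in\Gamma\cap\Gamma'$. By (G2), for generic $(z_0,z)$ no line through $z$ meets a line through $z_0$.

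A simple sphere not contained in $D$ that satisfies the constraints meets $D$ transversely, at $z_0$ and at a point $z\in\Gamma\cap\Gamma'$. We may assume that $(z_0,z)$ is a regular value of the two-point evaluation map of such spheres, and that no curve of degree two in $D$ that is rational contains both points. These spheres then compute $m_A$. As in Proposition \ref{prop:lines}, they contribute $m_A\,\gamma\cdot\gamma'$ in total.

The simple spheres of degree two in $D$ through the generic point $z_0$ are free. So they have $u^*TD=\O(2)\oplus\O$ and are finite in number. There is one for each conic class, and for $d=2$ there are also some of class $h$. By (N), a sphere $C$ of this kind contributes $(C\cdot\gamma)(C\cdot\gamma')$. This is zero for the class $h$, because $h\in R$.

All the solutions are cut out transversely and no degenerate ones occur. By Gromov compactness, their signed number is unchanged by a small generic perturbation of $J$ and of the constraints. It is therefore the Gromov--Witten invariant.

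(2) By Zinger's theorem \cite[Section 1.2]{Zin11}, a genus one invariant of a symplectic $6$-manifold in a class with $c_1>0$ equals $E_1+\frac{2-c_1}{24}E_0$. Here $E_g$ is the signed count of embedded curves of genus $g$, for generic $J$ and generic constraints. As $c_1(M)(\beta)=2$, the invariant is $E_1$.

Let generic almost complex structures and constraints converge to $J$ and $(\Gamma,\Gamma')$. A sequence of tori satisfying the constraints has a Gromov limit with exactly one non-constant component, since $\beta$ has area one. Suppose this component is a line. It lies in $D$ or passes through one of the generic points of $\Gamma\cap\Gamma'$, so it is embedded by (G2). The limit then consists of the line and a constant subcurve of genus one attached at one point. In such a limit of smooth tori, the derivative of the line vanishes at the attaching point (\cite[Theorem 1.2]{Zin09}; see also \cite{DW}). This is a contradiction.

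Hence every limit is a $J$-holomorphic torus. It does not lie in $D$, whose curves of degree one are rational. So it is regular, and it meets $D$ transversely at one point, which belongs to $\Gamma\cap\Gamma'$. The same compactness argument shows that the $J$-holomorphic tori through a generic point of $D$ compute $\langle\pt\rangle_{1,\beta}$. The local computation in Proposition \ref{prop:lines} now gives the formula.
\end{proof}

\section{Topology of symplectic fillings}\label{sec:topology}

\subsection{The degree of the evaluation map}

Call $e\in\E$ \emph{planar} if $n_{i_*e}=0$. The model is a line in the exceptional plane of a blow-up.

\begin{lemma}\label{lem:planar}
Let $e$ be planar and $\beta=i_*e$. Then $e\in R$ and $\E_\beta=\{e\}$. There is a class $P_e\in H^2(M;\Q)$ with
\begin{equation}\label{eq:plane}
i^*P_e=e,\qquad\int_MP_e\,\alpha\alpha'=\alpha(\beta)\,\alpha'(\beta)\quad\text{for all }\alpha,\alpha'\in H^2(M;\Q).
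\end{equation}
Distinct planar classes have intersection number zero.
\end{lemma}

\begin{proof}
For $\gamma\in V$, Proposition \ref{prop:lines} gives $\sum_{e'\in\E_\beta}(e'\cdot\gamma)^2=0$. So $\E_\beta\subset R$. Two elements of $\E_\beta$ differ by an element of $V$, hence coincide.

Define $P_e$ by $\int_MP_e\,y=-\langle\beta,y\rangle_\beta$. Then $i^*P_e=-S_\beta e=e$. This proves the second formula in \eqref{eq:plane} when $\alpha=H$ or $\alpha'=H$. When $\alpha$ and $\alpha'$ both vanish on $\beta$, it follows from \eqref{eq:pullback}. By bilinearity it holds in general.

If $e'$ is also planar, computing $\int_MP_eP_{e'}\alpha$ in two ways gives
\[
(e\cdot e')(e\cdot i^*\alpha)=(e\cdot e')(e'\cdot i^*\alpha).
\]
If $e\cdot e'\ne0$, then $e-e'\in V\cap R=0$.
\end{proof}

\begin{proposition}\label{prop:degree}
Some $e\in\E$ is not planar. The manifold $M$ is simply connected, $[\Omega]=H$ and $c_1(M)=2H$. If $\beta=i_*e$ and $n_\beta\ne0$ in a field $\F$, then $i^*\colon H^2(M;\F)\to H^2(D;\F)$ is injective.
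\end{proposition}

\begin{proof}
There are two distinct $(-1)$-curves that meet, so one of them is not planar. Let $\beta$ be its class in $M$. Choose a component $\U_0\to\M_0$ of $\U_\beta$ on which $\ev$ has non-zero degree.

Removing finitely many points from a $4$-manifold does not change $\pi_1$ or $H^2$. So the section $\sigma$ induces an isomorphism $\pi_1(\M_0\cap\M^\circ_\beta)\to\pi_1(\U_0)$. Since $\phi$ takes values in the simply connected surface $D$, the map $\ev|_{\U_0}$ lifts to the universal cover $\widetilde M$. As the degree is non-zero, $\widetilde M$ is compact and the lift is onto.

The set $\ev^{-1}(D)\cap\U_0$ is the union of the image of $\sigma$ and finitely many fibers, each of which meets the closure of that image. It is therefore connected, and so is the preimage of $D$ in $\widetilde M$. This preimage has $|\pi_1(M)|$ components. Hence $M$ is simply connected, and $[\Omega]=H$ by the Hurewicz theorem.

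Now let $\beta=i_*e$ with $n_\beta\neq0$ in $\F$, and let $\alpha\in H^2(M;\F)$ satisfy $i^*\alpha=0$. Then $\alpha(\beta)=0$, so $\ev^*\alpha=\pi^*a$ for some $a$. The restriction of $a$ to $\M_\beta^\circ$ is $\phi^*i^*\alpha=0$, so $a=0$. Thus $n_\beta\alpha=\ev_*\ev^*\alpha=0$, and $\alpha=0$.

Finally, $i^*c_1(M)=2h$ and $H^2(M;\Z)$ is torsion-free. Taking $\F=\Q$ gives $c_1(M)=2H$.
\end{proof}

\subsection{The classes of lines}

We now identify $H^2(M;\Q)$ with $R$. The map $i_*\colon R\to H^4(M;\Q)$ is then an isomorphism, and $\int_MH\alpha\alpha'=\alpha\cdot\alpha'$. Put
\[
\rho=b_2(M),\qquad v=\dim V=10-d-\rho.
\]
Let $\bar e$ be the orthogonal projection of $e\in\E$ to $R$. It satisfies $h\cdot\bar e=1$. We write $\bar e^\perp$ for its orthogonal complement in $R$.

\begin{lemma}\label{lem:sweep}
Let $e$ be non-planar, and put $\beta=i_*e$, $n=n_\beta$ and $k=|\E_\beta|$. Then
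\begin{gather}
\sum_{e'\in\E_\beta}e'=k\bar e,\qquad nv=k(1+\bar e^2),\label{eq:trace}\\
\alpha\smile\alpha'=(\alpha\cdot\alpha')\,i_*\bar e\quad\text{for }\alpha,\alpha'\in\bar e^\perp.\label{eq:cup}
\end{gather}
If the intersection form does not vanish identically on $\bar e^\perp$, then
\begin{equation}\label{eq:norm}
\bar e^2=-\frac1{v+1},\qquad k=n(v+1).
\end{equation}
\end{lemma}

\begin{proof}
All elements of $\E_\beta$ project to $\bar e$. Their sum is $S_\beta h-nh$, which lies in $R$; this gives the first equality. Their components in $V$ have square $-1-\bar e^2$. The second equality is obtained by taking the trace of the form $S_\beta\gamma\cdot\gamma'$ on $V$, where it vanishes.

The two sides of \eqref{eq:cup} have the same pairing with $H$. Both pair to zero with $\bar e^\perp$, by \eqref{eq:pullback}. Hence they are equal. Applying \eqref{eq:pullback} again,
\[
0=\langle\alpha\alpha',i_*h\rangle_\beta=(\alpha\cdot\alpha')\,S_\beta\bar e\cdot h=(\alpha\cdot\alpha')(n+k\bar e^2).
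\]
If the form is non-zero on $\bar e^\perp$, then $n=-k\bar e^2$. Together with \eqref{eq:trace} this gives \eqref{eq:norm}.
\end{proof}

\begin{proposition}\label{prop:types}
Every del Pezzo pair is of one of the following types.
\[
\begin{array}{c|c|c|l|l}
\text{type}&d&\rho&\text{the non-empty sets }\E_\beta&n_\beta\\ \hline
\mathrm{I}&2,3,4,5&1&\E&12,6,4,3\text{ respectively}\\
\mathrm{I'}&2&1&\text{two sets of $28$ elements}&6,6\\
\mathrm{II}&6&2&\text{the two triples of disjoint curves}&1,1\\
\mathrm{III}&6&3&\text{the three pairs of opposite sides}&1,1,1\\
\mathrm{IV}&7&2&\{e_0\},\ \{e_1,e_2\}&0,1
\end{array}
\]
\end{proposition}

\begin{proof}
\emph{Case 1: there is a planar class $e'$.} Let $e$ be any non-planar class, and put $r=e'\cdot e=e'\cdot\bar e\ge0$. Pairing \eqref{eq:cup} with $P_{e'}$ and using \eqref{eq:plane}, we get
\[
r\,(\alpha\cdot\alpha')=(\alpha\cdot e')(\alpha'\cdot e')\quad\text{on }\bar e^\perp .
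\]
The right-hand side is not identically zero. Otherwise $e'$ would be proportional to $\bar e$, hence equal to it, and $r$ would be $-1$. So $r>0$, and the form on $\bar e^\perp$ is non-zero and positive semidefinite. As $R$ has signature $(1,\rho-1)$, this forces $\rho=2$.

Substituting $\alpha=\alpha'=h-e'/r$ gives $d+1=(1+1/r)^3$. Therefore $r=1$ and $d=7$. If $e'$ were an end of the chain, the other end would be disjoint from it and hence planar. Then $R$ would contain the three independent classes $h,e_1,e_2$. So $e'=e_0$, and $e_1,e_2$ are not planar by Lemma \ref{lem:planar}. By \eqref{eq:norm} we have $k=2n$, which gives type IV.

In the remaining cases no class is planar.

\emph{Case 2: $\rho=1$.} Here $\bar e=h/d$ and $v=9-d$. By \eqref{eq:trace}, $S_\beta h=(n+k/d)h$. It follows that $S_\beta e=sh$ with $ds=n+k/d$, and that
\[
n=\frac{k(d+1)}{d(9-d)},\qquad s=\frac{10k}{d^2(9-d)}.
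\]
Let $\sigma_j$ be the sum of $(e\cdot e')^j$ over $e'\in\E_\beta\setminus\{e\}$. Pairing $S_\beta e=sh$ with $h$ and with $e$ gives
\begin{equation}\label{eq:sigma}
n-1+\sigma_1=ds,\qquad -n+1+\sigma_2=s.
\end{equation}
We have $\sigma_2-\sigma_1=2\varepsilon$, where $\varepsilon=1$ if $d=2$ and $h-e\in\E_\beta$, and $\varepsilon=0$ otherwise. Subtracting the two equations, we obtain
\[
k=(1+\varepsilon)\,\frac{d^2(9-d)}{d^2-4d+5}.
\]
This is $28(1+\varepsilon),27,16,10$ for $d=2,3,4,5$, and it is not an integer for $d=6,7$. We get types I and I$'$.

\emph{Case 3: $\rho\ge2$.} The cubic form $C(\alpha)=\int_M\alpha^3$ is non-zero, and it vanishes on every hyperplane $\bar e^\perp$. So it is divisible by each of the linear forms $\alpha\mapsto\alpha\cdot\bar e$. These forms span the dual of $R$, and distinct ones are not proportional, since they take the value $1$ on $h$. Hence there are at most three of them, and $\rho\le3$.

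Suppose $\rho=3$. Then $C=d\lambda_1\lambda_2\lambda_3$, where $\lambda_j(\alpha)=\alpha\cdot\bar e_j$. Differentiation in the direction $h$ gives
\[
3\,\alpha\cdot\alpha=d(\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1).
\]
Inverting this quadratic form, we find $\bar e_j^2=-3/d$. On the other hand, \eqref{eq:norm} applies and gives $\bar e_j^2=-1/(8-d)$. So $d=6$, $v=1$ and $k=2n$. As $|\E|=6$, there are exactly three sets $\E_\beta$, each with $k=2$ and $n=1$.

Suppose $\rho=2$. Choose $w\in R\otimes\R$ with $w\cdot h=0$ and $w^2=-1$, and write $\bar e=h/d+tw$. The form vanishes on $\bar e^\perp$ exactly when $\bar e^2=0$. By \eqref{eq:norm}, the number $dt^2=1-d\bar e^2$ is therefore $1$ or $9/(9-d)$. Since $w+th$ is orthogonal to $\bar e$, the equation $C(w+th)=0$ holds, and it reads
\[
C(w)=t(3-dt^2).
\]
At least two distinct values $t,t'$ occur, and any two satisfy $d(t^2+tt'+t'^2)=3$. If $t^2\ne t'^2$, say $dt^2=1$ and $dt'^2=a=9/(9-d)$, this implies $a=(2-a)^2$. Then $a$ is $1$ or $4$, which is impossible. Hence $t'=-t$ and $dt^2=3$. So $d=6$, $v=2$ and $k=3n$. There are exactly two sets $\E_\beta$, each with $k=3$ and $n=1$.

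In both situations, \eqref{eq:trace} gives $e\cdot\sum_{e'\in\E_\beta}e'=k\bar e^2=-1$. So the curves in each $\E_\beta$ are pairwise disjoint. For $\rho=2$ this is type II. For $\rho=3$, suppose that a pair had a common neighbor $e''$ in the hexagon. The difference of the pair spans $V$ and is orthogonal to $e''$. Then $e''\in R$, which contradicts $\overline{e''}^{\,2}=-1/2$. So we have type III.
\end{proof}

In every case $V\ne0$. It equals $h^\perp$ if $\rho=1$, and otherwise it is spanned by the differences within the sets $\E_\beta$. Thus the degree and the type determine $V$ and $R$. By \eqref{eq:cup} they also determine the cubic form on $R$.

Since $V\neq0$, Proposition \ref{prop:lines} and Lemma \ref{lem:more}(2) have the following consequences for every class $\beta$ of degree one:
\begin{gather}
n_\beta=0\quad\text{if }\E_\beta=\emptyset,\label{eq:empty}\\
\langle\pt\rangle_{1,\beta}=0,\qquad\langle y,y'\rangle_{1,\beta}=0\quad\text{for all }y,y'\in H^4(M;\Q).\label{eq:tori}
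\end{gather}

\subsection{Chern classes}

Write $\chi=\chi(M)$ and $c_2(M)=i_*\kappa$ with $\kappa\in R$. Since $TM|_D$ is the sum of $TD$ and a line bundle of class $h$,
\[
h\cdot\kappa=\chi(D)+h^2=12.
\]

\begin{proposition}\label{prop:chern}
For every $e\in\E$ and $\beta=i_*e$,
\begin{equation}\label{eq:chern}
|\E_\beta|\,(e\cdot\kappa)=n_\beta\,(12-\chi).
\end{equation}
The degree and the type therefore determine $\chi$ and $\kappa$. For $\rho=1$ and $d=2,3,4,5$ we have $\chi=-16,-6,0,4$. For types \textup{II}, \textup{III} and \textup{IV} we have $\chi=6,8,6$.
\end{proposition}

\begin{proof}
Getzler \cite[Theorem 1.8]{Get} proved the relation
\[
12\delta_{2,2}-4\delta_{2,3}-2\delta_{2,4}+6\delta_{3,4}+\delta_{0,3}+\delta_{0,4}-2\delta_{b}=0
\]
among the symmetrized boundary strata of codimension two in $\overline{\M}_{1,4}$. We use his notation, except that his $\delta_\beta$ is our $\delta_b$. We pair this relation with the genus one Gromov--Witten class in the class $\beta$ with four insertions $H$, and use the splitting, genus reduction and divisor axioms \cite{FO}.

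As $\beta$ has area one, exactly one vertex of each dual graph carries a non-zero class. In the class zero, the only non-vanishing invariants of genus at most one are the triple products and
\[
\langle\alpha\rangle_{1,0}=-\frac1{24}\int_Mc_2(M)\,\alpha .
\]
The contributions are as follows.
\begin{itemize}
\item In $\delta_{2,2}$ and $\delta_{2,3}$ the genus one vertex is bivalent, so it must carry $\beta$. These terms are multiples of $\langle H^2,H^2\rangle_{1,\beta}$ and $\langle H^3,H\rangle_{1,\beta}$. They vanish by \eqref{eq:tori}.
\item In $\delta_{0,3}$ and $\delta_b$ there are two genus zero vertices of valence four. These terms vanish.
\item Each of the six components of $\delta_{2,4}$ contributes $-\frac1{24}\langle H^2,c_2(M)\rangle_\beta$.
\item Each of the four components of $\delta_{3,4}$ contributes $-\frac1{24}n_\beta\int_Mc_2(M)H$.
\item The graph of $\delta_{0,4}$ has a loop, which inserts the class $\chi\cdot\pt$, and an automorphism group of order two. It contributes $\frac12n_\beta\chi$.
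\end{itemize}
Adding up and multiplying by two, we obtain
\[
\langle H^2,c_2(M)\rangle_\beta-24n_\beta+n_\beta\chi=0 .
\]
By Proposition \ref{prop:lines}, the first term is $S_\beta h\cdot\kappa=12n_\beta+|\E_\beta|(e\cdot\kappa)$. This proves \eqref{eq:chern}.

For $d\le6$ we have $h=\frac d{|\E|}\sum_{e}e$, so $12=h\cdot\kappa=d\,n_\beta(12-\chi)/|\E_\beta|$. For $d=7$ we have $h=3e_0+2e_1+2e_2$, so $12=2(12-\chi)$. This gives the values of $\chi$. Then \eqref{eq:chern} determines $\kappa$, because $\E$ spans $\Lambda_\Q$.
\end{proof}

\subsection{Torsion}

We use the small quantum product of the monotone manifold $M$, with coefficients in the group ring $\F[H_2(M;\Z)]$ over a field $\F$. It is associative (\cite[Chapter 11]{MS}; see \cite{SW} for $\F=\F_p$). The monomial $q^B$ has degree $4H(B)$.

When $\rho=1$, the component in $V$ of a conic class has square $-4/d$. The trace of the identity in Lemma \ref{lem:more}(1) then gives
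\begin{equation}\label{eq:conics}
(9-d)\,m_A=\frac4d\;\#\{\text{conic classes $f$ with }i_*f=A\}.
\end{equation}

\begin{proposition}\label{prop:torsion}
Type \textup{I$'$} does not occur. If $d\ge5$, then $i_*\colon\Lambda\to H_2(M;\Z)$ is surjective.
\end{proposition}

\begin{proof}
Suppose the pair has type I$'$. Let $\beta\ne\beta'$ be the two classes, and put $A=\beta+\beta'$. In \eqref{eq:sigma} we have $n=6$ and $s=10$, so $\sigma_1=15$. Each $e\in\E$ has intersection number $1$ with exactly $27$ elements of $\E$. Hence $12$ of these lie in the set that does not contain $e$. There are thus $28\cdot12$ singular fibers of class $A$, and they belong to $28\cdot12/6=56$ conic classes. By \eqref{eq:conics}, $m_A=16$.

On the other hand, $b_3(M)=20$ by Proposition \ref{prop:chern}. Choose $a,a'\in H^3(M;\Q)$ with $a\smile a'=\pt$. Since $H^1$ and $H^5$ vanish, $H*a=0$. Put $\nu=6q^\beta+6q^{\beta'}$. By \eqref{eq:empty} and the divisor axiom,
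\[
H*H=H^2+\nu,\qquad H*\pt=\tfrac12\nu H^2+2\sum_Bm_Bq^B,\qquad a*a'=\pt+\mu H
\]
for some $\mu$ in the group ring. The $H^4$-component of $H*(a*a')=0$ gives $\mu=-\nu/2$. Its $H^0$-component then gives $4\sum_Bm_Bq^B=\nu^2$. Comparing coefficients of $q^A$ yields $m_A=18$, a contradiction.

For the second claim, it suffices to show that $i^*$ is injective on $H^2(M;\F_p)$ for every prime $p$. By Propositions \ref{prop:degree} and \ref{prop:types}, the only remaining case is $d=5$ and $p=3$.

In that case all five conic classes have the same image $A$, so $m_A=1$ by \eqref{eq:conics}. Every $n_\beta$ is $0$ or $3$. Hence, for $x\in H^2(M;\F_3)$,
\[
H*x=Hx+\sum_\beta x(\beta)\,n_\beta\,q^\beta=Hx.
\]
Suppose $\alpha\in H^2(M;\F_3)$ is non-zero and $i^*\alpha=0$. Then $H*\alpha=i_*i^*\alpha=0$. Choose $y\in H^4(M;\F_3)$ with $\alpha\smile y=\pt$, and write $\alpha*y=\pt+\sum_\beta x_\beta q^\beta$ with $x_\beta\in H^2(M;\F_3)$. Then
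\[
0=H*(\alpha*y)=H*\pt+\sum_\beta Hx_\beta\,q^\beta .
\]
The coefficient of $q^A$ on the right is $2m_A=2$, which is not zero in $\F_3$. This is a contradiction.
\end{proof}

\begin{remark}
The splitting of the $56$ curves into two halves in type I$'$ recalls the nodal quartic double solids of Artin--Mumford \cite{AM}, whose resolutions have $2$-torsion in homology. Lines alone do not exclude it, which is why we needed spheres of degree two.
\end{remark}

\subsection{Classification of the fillings}

We use two results from differential topology. The first is Wall's theorem \cite{Wall}: a closed oriented simply connected spin $6$-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$, the group $H^2$ with its triple product, and $p_1$. The second is the following case of Kreck's modified surgery theory.

\begin{theorem}[{Kreck \cite[Theorems 4 and 5]{Kre}}]\label{thm:kreck}
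Let $W$ and $W'$ be compact simply connected $6$-manifolds with the same Euler characteristic and a common boundary. Suppose that their stable normal bundles have $3$-connected lifts to a fibration $B\to BO$ that agree on the boundary. If $W\cup-W'$ is null-bordant over $B$, then $W$ and $W'$ are diffeomorphic.
\end{theorem}

\begin{proposition}\label{prop:diffeo}
Let $(M,D)$ and $(M',D)$ be del Pezzo pairs of the same degree and type, and suppose that $i_*$ is surjective on $H_2(\,\cdot\,;\Z)$ for both. Then $M$ is diffeomorphic to $M'$, and $W$ is diffeomorphic to $W'$.
\end{proposition}

\begin{proof}
In each of the types I--IV, the classes $i_*e$ take exactly $\rho$ distinct values. They generate the group $H_2(M;\Z)$, which has rank $\rho$. So this group is free and equals $\Lambda/(\Lambda\cap V)$. By duality, all the homology of $M$ is torsion-free.

We obtain an isomorphism $H_2(M;\Z)\cong H_2(M';\Z)$ that commutes with the maps from $\Lambda$. It preserves the triple product, $c_1=2H$ and $c_2$, and hence also $p_1=c_1^2-2c_2$. Both manifolds are spin and simply connected, with the same Euler characteristic. By Wall's theorem they are diffeomorphic.

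The manifolds $W$ and $W'$ are spin and have equal Euler characteristics. They are simply connected, because $Y_d$, $D$, $M$ and $M'$ are. Since $H_3(M,W)\cong H_1(D)=0$, the group $H_2(W;\Z)$ is the kernel of $H$ on $H_2(M;\Z)$. Hence $H_2(W;\Z)$ and $H_2(W';\Z)$ are identified with one free group $G$, compatibly with the maps from $H_2(Y_d;\Z)$. This gives $3$-connected lifts to $B=B\mathrm{Spin}\times K(G,2)$. They agree on the simply connected boundary.

Let $Z=W\cup-W'$. The restriction $H^2(M;\Z)\to H^2(W;\Z)$ is onto. So the classes coming from $K(G,2)$ extend to corresponding classes on $M$ and $M'$, and these agree on $N(D)$. Gluing $N(D)\times[0,1]$ to $(M\sqcup-M')\times[0,1]$ gives a bordism from $M\sqcup-M'$ to $Z$ over which the classes extend. Therefore their triple products, and their products with $p_1$, vanish on $Z$.

After surgery over $B$, we may assume that $Z$ is simply connected and that $H_2(Z;\Z)\to G$ is an isomorphism. By Wall's theorem, $Z$ is then a connected sum of copies of $S^2\times S^4$ and $S^3\times S^3$. It bounds a boundary connected sum of copies of $S^2\times D^5$ and $S^3\times D^4$, over which the map to $B$ extends. Theorem \ref{thm:kreck} completes the proof.
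\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(M,D)$ be the pair given by Lemma \ref{lem:cap}. By Proposition \ref{prop:torsion}, its type is one of I--IV, and so is determined by $d$ and $\rho$. Each possibility is realized by one of the del Pezzo threefolds $X$ listed in the introduction. For these, $i_*$ is surjective by the Lefschetz hyperplane theorem.

For any del Pezzo pair, the cokernel of $i_*$ is
\[
H_2(M,D;\Z)\cong H_2(W,\partial W;\Z)\cong H^4(W;\Z).
\]
It is finite by Proposition \ref{prop:degree}. The manifold $W$ is simply connected, with $b_2(W)=\rho-1$, $b_4(W)=b_5(W)=0$ and $\chi(W)=\chi(M)-\chi(D)$. By Proposition \ref{prop:chern}, it has the Betti numbers of $W_X$.

If $H^4(W;\Z)=0$, then Proposition \ref{prop:diffeo} shows that $W$ is diffeomorphic to $W_X$. The group vanishes for $d\ge5$ by Proposition \ref{prop:torsion}. It also vanishes for every Stein filling, and in particular for $W_X$, since a Stein domain of real dimension six has the homotopy type of a $3$-complex. Finally, the two fillings for $d=6$ are distinguished by $b_2$.
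\end{proof}

\begin{remark}
The manifolds $Y_3$ and $Y_2$ are the Brieskorn manifolds of
\[
z_0^3+z_1^3+z_2^3+z_3^3\quad\text{and}\quad z_0^2+z_1^4+z_2^4+z_3^4 .
\]
So every symplectically aspherical filling of these links has third Betti number equal to the Milnor number, $16$ or $27$. Every Stein filling is diffeomorphic to the Milnor fiber.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Factorizations of fibered Dehn twists}

Let $F_d$ be the Stein domain obtained from $D$ by removing a neighborhood of a smooth anticanonical curve. Its boundary is a Boothby--Wang bundle, so it has a fibered Dehn twist $\tau_\partial$. Lefschetz pencils on del Pezzo threefolds factor $\tau_\partial$ into right-handed Dehn twists along Lagrangian spheres. Oba \cite{Oba21} used the two threefolds of degree $6$ in this way to obtain a mapping class group relation. We show that no other lengths are possible.

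\begin{theorem}\label{thm:twist}
Suppose that $\tau_\partial$ is symplectically isotopic, relative to $\partial F_d$, to a product of $\ell$ right-handed Dehn twists along Lagrangian spheres. Then $\ell=36,24,16,10,4$ for $d=2,3,4,5,7$ respectively, and $\ell\in\{4,6\}$ for $d=6$.
\end{theorem}

\begin{proof}
The contact open book with page $F_d$ and monodromy $\tau_\partial$ is $(Y_d,\xi_d)$, by Chiang--Ding--van Koert \cite{CDK}. The factorization therefore gives a Stein filling $W$, obtained from $F_d\times D^2$ by attaching $\ell$ handles of index three. Since $\chi(F_d)=\chi(D)=12-d$, the associated del Pezzo pair satisfies
\[
\ell=\chi(F_d)-\chi(W)=2(12-d)-\chi(M).
\]
The values of $\chi(M)$ are listed in Proposition \ref{prop:chern}.
\end{proof}

\subsection{Monotone symplectic $6$-manifolds}

\begin{theorem}\label{thm:fano}
Let $(M,\Omega)$ be a closed connected symplectic $6$-manifold with $c_1(M)=2[\Omega]$. Suppose that $[\Omega]$ is Poincar\'e dual to a connected symplectic submanifold $D$, and put $d=\int_M\Omega^3$.
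\begin{enumerate}
\item If $5\le d\le7$, then $M$ is diffeomorphic to a del Pezzo threefold of degree $d$.
\item If $2\le d\le4$, then $M$ is simply connected and has the Betti numbers and Chern numbers of a del Pezzo threefold of degree $d$. It is diffeomorphic to that threefold if $H_2(D;\Z)\to H_2(M;\Z)$ is surjective.
\end{enumerate}
\end{theorem}

\begin{proof}
By adjunction, $c_1(D)=[\Omega|_D]$ and $c_1(D)^2=d$. A closed monotone symplectic $4$-manifold is symplectomorphic to a del Pezzo surface with a K\"ahler form \cite{OO96,McD98}. So $(M,D)$ is a del Pezzo pair. The claims follow from Propositions \ref{prop:degree}, \ref{prop:types}, \ref{prop:chern}, \ref{prop:torsion} and \ref{prop:diffeo}, by comparison with the del Pezzo threefold of the same degree and type.
\end{proof}

\end{document}
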